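# Non-arithmetic groups generated by involutions in hyperbolic spaces of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** By theorems of Vinberg and Prokhorov, hyperbolic spaces of large dimension have no discrete reflection groups of finite covolume. We show that for every $n\ge 6$ the space $\mathbb H^n$ has infinitely many pairwise incommensurable non-arithmetic discrete groups of finite covolume which are generated by involutions. The quotients are non-compact orbifolds with simply connected underlying spaces. The main step is a connectivity theorem for a graph formed by vectors of square $1$ in an integral hyperbolic lattice.

## 0. Introduction

A question of A. Petrunin, recorded in [Be, §1], asks whether hyperbolic spaces of large dimension have discrete isometry groups of finite covolume generated by elements of finite order. The expected answer stated there is no.

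We show that such groups exist, that they need not be arithmetic, and that each dimension has infinitely many commensurability classes of them. All our groups have cusps. The question for cocompact groups is not settled here.

## 1. Crystallographic groups generated by involutions

Let $V$ be a real quadratic space of signature $(n,1)$, with product $(y,z)$ and square $y^2$. The space $\mathbb H^n$ is one sheet of the hyperboloid $y^2=-1$, and its isometry group is the group $O^+(V)$ preserving this sheet. If $u^2>0$, then $s_u$ denotes the reflection in $u$. The word *lattice* always means a non-degenerate integral quadratic module, and $I_{n,1}$ is the odd unimodular lattice of signature $(n,1)$. A discrete subgroup of $O^+(V)$ of finite covolume is called *crystallographic*. Commensurability is understood up to conjugation.

Crystallographic reflection groups do not exist for large $n$ ([V2], [P]). The preprint [GZ] gives the bound $n\le 21$, which is attained by an example of Borcherds [Bo]. The arithmetic ones form finitely many commensurability classes ([N], [ABSW]). Non-arithmetic ones have been constructed for $n\le 12$ and $n=14,18$, see [V3]. Infinitely many commensurability classes of reflection groups exist for $n=2,3$, where this is classical, and for $n=4,5$ by [BDR]. If all elements of finite order are allowed as generators, Conway's description [C] of the automorphism group of the even unimodular lattice of signature $(25,1)$ gives an arithmetic example with $n=25$.

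**Theorem 1.** *For every $n\ge 6$ there are infinitely many pairwise incommensurable non-arithmetic crystallographic groups in $\mathbb H^n$ which are generated by involutions.*

A discrete group generated by elements with fixed points has a simply connected quotient of $\mathbb H^n$ [Ar]. This gives the statement about orbifolds in the abstract.

The groups of Theorem 1 are made from two arithmetic groups.

**Definition 1.** Fix $e\in V$ with $e^2=1$ and a lattice $I\cong I_{n-1,1}$ in $e^\perp$. Let $\Pi$ be the mirror of $s=s_e$, and let $C=O^+(I)$ act trivially on $e$. For $a=1,2$ put
$$
r_a=\sqrt a\,e,\qquad L_a=\mathbb Zr_a\oplus I,\qquad N_a=2\mathbb Zr_a\oplus I,
$$
$$
G_a=\{g\in O^+(L_a)\mid g(N_a)=N_a\}.
$$

**Theorem 2.** *For $n\ge 6$ the groups $G_1$ and $G_2$ are generated by involutions.*

Theorem 2 is proved in Sections 2–4. Here we deduce Theorem 1 from it. We use the gluing of Gromov and Piatetski-Shapiro [GPS], performed along a mirror as in [V3], and repeated doubling as in [Al]. Gluing was used to produce many commensurability classes in [Ra], [GL] and [BDR].

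**Proof of Theorem 1.** An automorphism of a lattice $L$ has *level $2$* if it acts trivially on $L/2L$.

Call $r\in L_a$ *distinguished* if $r^2=a$ and $r\equiv r_a \pmod{2L_a}$. Then $(r,L_a)\subset a\mathbb Z$, so $s_r$ has level $2$ and belongs to $G_a$. The group $G_a$ permutes the distinguished vectors. Indeed, for $a=1$ the class $r_1+2L_1$ is determined by $N_1$. For $a=2$ the class $r_2+2L_2$ is the only non-zero class having even products with all of $L_2$.

Two distinguished vectors satisfy $(r,r')\equiv a\pmod{2a}$, so $|(r,r')|\ge a$. Hence their mirrors coincide or are disjoint. The stabilizer of $\Pi$ in $G_a$ is $C\times\langle s\rangle$.

Let $G\subset G_a$ be a subgroup of finite index containing $C$ and $s$. The $G$-translates of $\Pi$ cut $\mathbb H^n$ into closed convex sets, which we call *$G$-chambers*.

**Lemma 1.** *Let $G\subset G_1$ and $G'\subset G_2$ be subgroups of finite index which contain $C$ and $s$ and are generated by involutions. Let $D$ be a $G$-chamber and $D'$ a $G'$-chamber, adjacent to $\Pi$ from opposite sides. Let $A\subset G$ and $A'\subset G'$ be their stabilizers. Then $\Gamma=\langle A,A'\rangle$ is a non-arithmetic crystallographic group generated by involutions.*

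*Proof.* The conjugates of $s$ generate a normal subgroup $R$ of $G$ which acts simply transitively on the $G$-chambers. Thus $G=R\rtimes A$. It follows that $A\cong G/R$ is generated by involutions and that $D/A$ has finite volume. The group $A$ is transitive on the walls of $D$, and the stabilizer of the wall $\Pi$ is $C$. The same holds for $A'$ and $D'$. In particular, $\Gamma$ is generated by involutions.

Consider the Bass–Serre tree of $A*_CA'$. Assign the chambers $\gamma D$, $\gamma D'$ to its vertices $\gamma A$, $\gamma A'$, and the hyperplane $\gamma\Pi$ to its edge $\gamma C$. The edges at a vertex correspond bijectively to the walls of its chamber, and these walls are pairwise disjoint. By induction along a path, all chambers beyond an edge lie beyond the corresponding wall. Hence the chambers of different vertices have disjoint interiors. An element of $\Gamma$ close to the identity therefore belongs to $A$, so $\Gamma$ is discrete.

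If a discrete subgroup $\Gamma$ of a Lie group $\mathcal G$ meets a closed subgroup $H$ in a subgroup of finite covolume in $H$, then $H/(H\cap\Gamma)\to \mathcal G/\Gamma$ is proper [R, Theorem 1.13]. We apply this to the stabilizer $H$ of $\Pi$ in $O^+(V)$. Since $\Pi/C$ has finite volume, the family $\Gamma\Pi$ is locally finite. A segment starting inside $D$ thus meets finitely many walls, and at each of them it passes into another chamber. So the chambers cover $\mathbb H^n$, and $\Gamma$ has finite covolume.

A subgroup of finite index in $C$ has only two proper non-zero invariant subspaces in $V\otimes\mathbb C$, namely $\mathbb Ce$ and its orthogonal complement. This follows from Borel density. The chamber $D$ has a second wall, since $G\ne C\times\langle s\rangle$. Therefore every subgroup of finite index in $A$ is absolutely irreducible. By Burnside's theorem, its $\mathbb Q$-span is $\operatorname{End}_{\mathbb Q}(L_1\otimes\mathbb Q)$. For $A'$ we get $\operatorname{End}_{\mathbb Q}(L_2\otimes\mathbb Q)$ in the same way. These two subalgebras of $\operatorname{End}(V)$ are different: a map which kills $I$ and sends $e$ to a non-zero vector of $I$ lies only in the first.

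The group $\Gamma$ contains unipotent elements, so it is not cocompact. A non-cocompact arithmetic group in $\mathbb H^n$ is commensurable with the group of units of a quadratic form over $\mathbb Q$ (see [BBKS, §3]). If $\Gamma$ were arithmetic, some subgroup of finite index would have a $\mathbb Q$-span of dimension at most $(n+1)^2$. This span cannot contain both algebras above. $\square$

Next we construct infinitely many subgroups $G'$. Cut $\mathbb H^n$ along the mirrors of *all* distinguished vectors of $L_2$. Let $P$ be a resulting chamber adjacent to $\Pi$, and let $B$ be its stabilizer in $G_2$. The reflections in the walls of $P$ generate a free product of groups of order $2$, and $G_2$ is the semi-direct product of this group with $B$. By Theorem 2, the quotient $B$ of $G_2$ is generated by involutions.

These mirrors form at least two $G_2$-orbits. To see this, take $c,z\in I$ with $c^2=0$ and $(c,z)=-1$. The vector $r_2+2c$ is distinguished, and it is orthogonal to $r_2+z\notin N_2$. On the other hand, $r_2^\perp\cap L_2\subset N_2$. Hence $P$ has a wall $\Pi'$ which is not equivalent to $\Pi$. Let $t$ be the reflection in $\Pi'$, and put $\tau=ts$. The group $\langle s,t\rangle$ is infinite dihedral.

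Let $E$ be generated by $B$ and the reflections in the walls of $P$ outside the two orbits $B\Pi$, $B\Pi'$. There is a retraction
$$\varphi:G_2\to\langle s,t\rangle$$
which kills $E$ and sends the reflections in these two orbits to $s$ and $t$ respectively. Since $G_2=\langle E,s,t\rangle$, the kernel of $\varphi$ is generated by the groups $\delta E\delta^{-1}$, $\delta\in\langle s,t\rangle$. For $k\ge1$ put
$$G^{(k)}=\ker\varphi\rtimes\langle s,\tau^ks\rangle .$$
This group has index $k$ in $G_2$, contains $C$ and $s$, and is generated by involutions. We apply Lemma 1 to $G=G_1$ and $G'=G^{(k)}$, with $D'\supset P$, and call the resulting group $\Gamma_k$.

Put $\delta_{2i}=\tau^i$ and $\delta_{2i+1}=\tau^it$. The chambers $\delta_{j-1}P$ and $\delta_jP$ are adjacent along the mirror of $\tau^js$. For $0<j<k$ this reflection is not in $G^{(k)}$. Hence $\delta_jP\subset D'$ for $0\le j<k$. Each generator of $\delta_jE\delta_j^{-1}$ either preserves $\delta_jP$ or reflects it in a wall which is not a translate of $\Pi$, because conjugates of $s$ do not lie in $\ker\varphi$. So it preserves $D'$, and
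$$\delta_jE\delta_j^{-1}\subset\Gamma_k\qquad(0\le j<k).\tag{1}$$

**Lemma 2.** *Let $\Lambda$ be a crystallographic group, and let $S\subset O^+(V)$ be a finite set spanning $\operatorname{End}(V)$. Then the elements $g\in O^+(V)$ with $gSg^{-1}\subset\Lambda$ form finitely many cosets $\Lambda g$.*

*Proof.* Suppose that $g_1,g_2,\dots$ are such elements in different cosets, and fix $p\in\mathbb H^n$. The elements of $g_iSg_i^{-1}$ move $g_ip$ by a bounded distance. If the image of $g_ip$ in $\mathbb H^n/\Lambda$ were far in a cusp, they would have a common fixed point at infinity. This is impossible, since $S$ spans $\operatorname{End}(V)$.

Thus we may change representatives and pass to a subsequence so that $g_i$ converges. By discreteness, $g_i\sigma g_i^{-1}$ is eventually constant for each $\sigma\in S$. Then $g_i^{-1}g_j$ is scalar for large $i,j$, so $g_i=g_j$. This is a contradiction. $\square$

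It remains to show that a commensurability class contains only finitely many $\Gamma_k$. By Margulis' theorem [M, Ch. IX], the commensurator $\Lambda$ of a non-arithmetic crystallographic group is crystallographic. It contains a conjugate of every group in the class.

The group $B$ is absolutely irreducible, by the argument of Lemma 1 applied to the walls $\Pi$ and $\Pi'$. Choose a finite set $S\subset B$ spanning $\operatorname{End}(V)$, and let $\nu$ be the number of cosets in Lemma 2.

Suppose that $g\Gamma_kg^{-1}\subset\Lambda$ and $k>2\nu$. By (1), two of the elements $g,g\tau,\dots,g\tau^\nu$ lie in the same coset. Hence $\tau^m\in g^{-1}\Lambda g$ for some $1\le m\le\nu$. The elements $\delta_0,\dots,\delta_{2m-1}$ represent all cosets of $\langle\tau^m\rangle$ in $\langle s,t\rangle$. By (1) again, $g^{-1}\Lambda g$ contains $\ker\varphi\rtimes\langle\tau^m\rangle$, which has finite index in $G_2$. Then $\Lambda$ is arithmetic, a contradiction. This proves Theorem 1. $\square$

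## 2. Graphs of unit vectors

A lattice $L$ is *admissible of dimension $n$* if it has signature $(n,1)$ and $|\det L|\le2$. In this section $n\ge5$. We use the linear forms $L\to\mathbb F_2$ given by
$$w(z)=z^2\bmod 2,\qquad \hat y(z)=(y,z)\bmod 2\quad (y\in L).$$
A vector $z$ is *odd* if $w(z)=1$, and it is a *unit vector* if $z^2=1$. The orthogonal complement of a unit vector has the same determinant as $L$. We need two standard facts.

**(A)** If $|\det L|=2$, there is exactly one non-zero class $r\in L/2L$ with $\hat r=0$. We call it the *radical class*. Its vectors have square $2$ modulo $4$, because the discriminant bilinear form is non-degenerate. Consequently, for either determinant,
$$\hat y=\hat z\ \text{ and }\ y^2\equiv z^2\!\!\pmod 4\quad\Longrightarrow\quad y\equiv z\!\!\pmod{2L}.$$
In particular, a primitive isotropic vector $c$ has $\hat c\ne0$, and hence $(c,L)=\mathbb Z$.

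**(B)** An odd admissible lattice is isomorphic to $\langle a\rangle\oplus I_{n-1,1}$, where $a=|\det L|$ (see [CS, Ch. 15]). Every admissible lattice has the form $U\oplus K$, where $U$ has an isotropic basis $c_0,c_1$ with $(c_0,c_1)=1$. For odd $L$ this follows from $I_{2,1}\cong U\oplus\langle1\rangle$. For even $L$ it follows from Meyer's theorem and (A). The vectors $c_0$ and $c_1+\kappa-\frac12\kappa^2c_0$, for even $\kappa\in K$, show that isotropic vectors generate $\ker w$.

**Definition 2.** A unit vector $v$ of a lattice $N$ is *ordinary in $N$* if $v^\perp\cap N$ contains an odd vector. The graph $Y(N)$ has the ordinary vectors as vertices. Two of them are adjacent if $|(v,v')|\le1$.

Thus adjacent vectors are either orthogonal, or satisfy $\pm v'=v+c$ with $c\perp v$ and $c^2=0$. If $N\subset N'$, then $Y(N)\subset Y(N')$. Two unit vectors $v,v'\in N$ with even product are both ordinary in $N$, since $v'-(v,v')v$ is odd and orthogonal to $v$.

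**Definition 3.** A *pair* $(L,x)$ consists of an odd admissible lattice $L$ and a linear form $x:L\to\mathbb F_2$ with $x\ne w$. The form $x=0$ is allowed. We put $N=\ker x$.

If $|\det L|=2$ and $x$ is non-zero on the radical class, let $Y(L,x)$ be the graph $Y(N)$ with additional edges joining $v$ to $s_r(v)$, for all vectors $r$ of square $2$ in the radical class. In all other cases put $Y(L,x)=Y(N)$.

A unit vector $v\in N$ fails to be ordinary exactly when $\hat v=w$ on $N$. Thus
$$v\text{ is ordinary in }N\iff \hat v\notin\{w,\ w+x\}.\tag{2}$$
This depends only on $v$ modulo $2L$. So automorphisms of level $2$ act on $Y(L,x)$. They include the reflections $s_r$ above and the reflections in all unit vectors of $L$. By (A) and (2), *the non-ordinary unit vectors of $N$ lie in at most two classes modulo $2L$.*

**Theorem 3.** *For every pair $(L,x)$ of dimension $n\ge6$ the graph $Y(L,x)$ is connected.*

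**Proof.** We use induction on $n$. The case $n=6$ is checked in Section 4. For $n\ge7$ the theorem follows at once from Lemmas 4 and 5 below. We first prove some existence statements.

**Lemma 3.** (a) *For a pair $(L,x)$ of dimension $n\ge5$, the vertices of $Y(N)$ lie in at least $2^{n-3}-2$ different classes modulo $2L$.*

(b) *Let $L$ be admissible of dimension $n\ge5$, odd or even, and let $x$ be any linear form. Then the primitive isotropic vectors $c$ with $x(c)=0$ lie in at least two different classes modulo $2L$.*

(c) *Let $(L,x)$ be a pair of dimension $n\ge6$, and let $c\in L$ be primitive isotropic with $x\ne\hat c$. Then there is $g\in Y(N)$ with $(g,c)=1$.*

*Proof.* We use three observations. First, a polynomial of degree at most $2$ on $\mathbb F_2^d$ which has a zero has at least $2^{d-2}$ zeros. Second, restriction to a subspace of codimension $k$ lowers the rank of a bilinear form by at most $2k$.

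Third, if $\hat z\notin\{0,w\}$ and $m\equiv z^2\pmod4$, then $z+2L$ contains a vector of square $m$. Indeed, by (B) there is a primitive isotropic $c$ with $(z,c)$ odd. By (A) we can change $z$ modulo $2L$ so that $(z,c)=1$. Then $(z+2jc)^2=z^2+4j$.

(a) The equations $w(z)=1$, $x(z)=0$ define an affine subspace of $L/2L$ of dimension at least $n-1$. On it, $(z^2-1)/2 \bmod 2$ is a polynomial of degree at most $2$. Its polar form is the product modulo $2$, which has rank at least $n-4>0$ there. So the polynomial is not constant, and it has at least $2^{n-3}$ zeros. By (A), at most two of them have $\hat z\in\{w,w+x\}$. The others lift to ordinary unit vectors.

(b) The polynomial $z^2/2 \bmod 2$ has at least $2^{n-3}\ge4$ zeros on $(\ker w\cap\ker x)/2L$. By (A), at most two of them, counting zero, have $\hat z\in\{0,w\}$. The others lift to isotropic vectors. Dividing by an odd number, we make these primitive.

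(c) The vectors $z$ with $(z,c)=1$ generate $L$, so one of them is odd. Adding a multiple of $c$, we get a unit vector $g_0$ with $(g_0,c)=1$. Write $L=\langle g_0,c\rangle\oplus K$. For even $\kappa\in K$,
$$g_\kappa=g_0+\kappa-\tfrac12\kappa^2c$$
is a unit vector with $(g_\kappa,c)=1$. The function $f(\kappa)=x(g_\kappa)$ has degree at most $2$ on $(K\cap\ker w)/2K$, a space of dimension at least $n-2\ge4$.

If $x(c)=1$, the polar form of $f$ has rank at least $n-4>0$, so $f$ has a zero. If $x(c)=0$ and $f$ has no zero, then $x(g_0)=1$ and $x|_K\in\{0,w|_K\}$. This gives $x=\hat c$ or $x=w$, which is excluded. Thus $f$ has at least four zeros. They give unit vectors of $N$ in four classes modulo $2L$, and one of these vectors is ordinary. $\square$

The next lemma moves a path off the unwanted vertices by passing through their links. This is the "bad simplex" method from the theory of homological stability, see [HV, §2].

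**Lemma 4.** *Let $n\ge7$, and assume Theorem 3 in dimension $n-1$. Let $(L,x)$ be a pair of dimension $n$. If two vertices of $Y(N)$ are connected in $Y(L)$, then they are connected in $Y(L,x)$.*

*Proof.* Orthogonal complements are taken in $L$. Call $v\in Y(L)$ *special* if $\hat v=w+x$, or equivalently, if $x=w$ on $v^\perp$. Call the other vertices *regular*. By (2), the regular vertices with $x(v)=0$ are exactly the vertices of $Y(N)$.

For regular $v$, the lattice $v^\perp$ with the restriction of $x$ is a pair. Its graph is non-empty by Lemma 3(a) and connected by assumption, and it is a subgraph of $Y(L,x)$. Denote by $[v]$ the component of $Y(L,x)$ which contains it. Clearly $[-v]=[v]$. If $v\in Y(N)$, then $v\in[v]$.

We will define $[v]$ for special $v$ too, and show that $[v]=[v']$ along every edge of $Y(L)$. This proves the lemma. There are three cases.

*Case 1: regular vertices in a family $v_j=v+jc$, $j\in\mathbb Z$, where $c\in v^\perp$ is primitive isotropic.* Whether $v_j$ is a regular vertex depends only on the parity of $j$. We claim that $[v_j]$ is the same for all regular $v_j$.

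If $x=\hat c$, the regular $v_j$ are pairwise adjacent vertices of $Y(N)$, and the claim holds. Let $x\neq\hat c$, and let $v_0$ be regular. We may assume that $x\ne\hat c$ on $v_0^\perp$. Otherwise $x=\hat c+\hat v_0=\hat v_1$. Then $v_1$ is regular, and $x$ vanishes on $v_1^\perp$ while $\hat c$ does not, so we shift the index by one.

Lemma 3(c) gives $g\in Y(v_0^\perp\cap N)$ with $(g,c)=1$, so $(g,v_1)=1$. The reflection $s_{v_1}$ has level $2$ and sends $v_0$ to $-v_2$. Hence
$$g'=s_{v_1}(g)=g-2v_1\in Y(v_2^\perp\cap N),\qquad (g,g')=-1.$$
Thus $[v_0]=[v_2]$. The same argument gives $[v_j]=[v_{j+2}]$ for all even $j$.

Suppose that $v_1$ is also a regular vertex. If $x(v_1)=0$, then $v_1\in Y(N)$ is adjacent to $g$, so $[v_1]=[v_0]$. If $x(v_1)=1$, put $d=g-v_1$. This is an isotropic vector of $v_1^\perp$, and it is primitive because $(d,c)=1$. Since $x(d)=1$, we have $x\ne\hat d$ on $v_1^\perp$. Lemma 3(c) gives $h\in Y(v_1^\perp\cap N)$ with $(h,d)=1$. Then $(h,g)=1$, and again $[v_1]=[v_0]$. Replacing the index $0$ by any even index, we get the claim.

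*Case 2: orthogonal regular vertices $v,v'$.* Put $Q=\langle v,v'\rangle^\perp$. It is admissible of dimension $n-2\ge5$. Suppose that some $g=v'+c$, with $c\in Q$ and $c^2=0$, lies in $Y(v^\perp\cap N)$. Then $[v]=[g]$, and $[g]=[v']$ by Case 1.

Let $x(v')=0$. By Lemma 3(b), allowing also $c=0$, the vectors $v'+c$ belonging to $N$ lie in at least three classes modulo $2v^\perp$. One of them is ordinary in $v^\perp\cap N$, as required. The case $x(v)=0$ is symmetric.

Let $x(v)=x(v')=1$. Then $x\ne w$ on $Q$. If $Q$ is odd, Lemma 3(a) gives a vertex of $Y(Q\cap N)$, and it lies in both $[v]$ and $[v']$.

If $Q$ is even, (B) gives a primitive isotropic $c\in Q$ with $x(c)=1$. Put $g=v'+c\in v^\perp\cap N$. On $v^\perp$ we have $w=\hat v'\ne\hat g$. Also $\hat g(v')=1$, while $(w+x)(v')=0$. By (2), $g$ is ordinary in $v^\perp\cap N$, as required.

*Case 3: edges at a special vertex $v$.* Every unit vector $g\in v^\perp$ is a regular vertex, since $\hat g(v)=0$ and $w(v)=(w+x)(v)=1$. The graph $Y(v^\perp)$ is non-empty and connected. By Cases 1 and 2, $[g]$ is the same for all its vertices $g$. We define $[v]$ to be this component.

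Let $v'\perp v$ be a unit vector. If $v'\in Y(v^\perp)$, then $[v']=[v]$ by definition. Otherwise take a primitive isotropic $c\perp v,v'$. By (2), $v'+c\in Y(v^\perp)$, and $[v']=[v'+c]=[v]$ by Case 1.

Finally, consider a family $v_j=v+jc$ with $c\in v^\perp$ primitive isotropic. Lemma 3(c), applied to the pair $(v^\perp,0)$, gives $g\in Y(v^\perp)$ with $(g,c)=1$. For even $j$ the vertex $v_j$ is special. The vertex $s_{v_1}(g)\in Y(v_2^\perp)$ is adjacent to $g$, so $[v_0]=[v_2]$ by Case 1. In the same way $[v_j]=[v]$ for all even $j$.

If $v_j\in Y(L)$ for an odd $j$, then $v_j$ and $v_1$ are regular, because $\hat v_j=\hat v_1\ne\hat v$. Since $(g,v_1)=1$, Case 1 gives $[v_j]=[v_1]=[g]=[v]$. $\square$

Lemma 4 lets us carry a path from a lattice to its neighbor in the sense of Kneser [K].

**Lemma 5.** *Let $n\ge7$, and assume Theorem 3 in dimension $n-1$. Then $Y(L)$ is connected for every odd admissible $L$ of dimension $n$.*

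*Proof.* We first prove the following by induction on $j$, for all such $L$ simultaneously.

$(*)$ *Let $v,v'\in L$ be unit vectors with even product. If some $z\in L$ with $z^2=4^j$ is orthogonal to both, then $v$ and $v'$ are connected in $Y(L)$.*

For $j=0$ we have the path $v,z,v'$. Let $j>0$. If $z\in2L$, we replace $z$ by $z/2$. Otherwise $\hat z\ne0$ by (A). Put
$$N=\ker\hat z,\qquad L'=N+\mathbb Z\cdot\tfrac12z .$$
The lattice $L'$ is integral, and $N$ has index $2$ in both $L$ and $L'$. Also $v,v'\in N$. So $L'$ is odd and admissible. By induction, applied to $z/2$, the vectors $v,v'$ are connected in $Y(L')$.

Take $y_0\in L\setminus N$ and put $y=2y_0\in N$. Then $N$ is the kernel of $\hat y$ on $L'$. This form differs from $w$, since $N$ is odd, and it vanishes on the radical class if there is one. Hence $Y(L',\hat y)=Y(N)$. The vectors $v,v'$ are ordinary in $N$, because their product is even. By Lemma 4 they are connected in $Y(N)\subset Y(L)$. This proves $(*)$.

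Now let $v,v'$ be any unit vectors with even product. If the product is zero, they are adjacent. Otherwise $K=\langle v,v'\rangle^\perp$ is positive definite of rank $n-1\ge6$. By Tartakowsky's theorem (see [HKK]), a positive definite lattice of rank at least $5$ represents every sufficiently large integer which it represents over all $\mathbb Z_p$.

For odd $p$, the form of $K$ modulo $p$ has rank at least $n-3\ge2$, so $K\otimes\mathbb Z_p$ represents all $p$-adic units. The space $K\otimes\mathbb Q_2$ represents $1$, so $K\otimes\mathbb Z_2$ represents $4^j$ for all large $j$. Thus $K$ represents some $4^j$, and $(*)$ applies.

Finally, let $v,v'\in Y(L)$ have odd product. Then $\hat v'\ne w$ on $v^\perp$. Otherwise $w=\hat v'$ or $w=\hat v+\hat v'$. The first equality contradicts (2), and the second gives $w(v)=0$. By Lemma 3(a) there is a unit vector $u\in v^\perp$ with $(u,v')$ even. It is adjacent to $v$ and connected to $v'$. $\square$

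This proves Theorem 3, apart from the case $n=6$. $\square$

## 3. Involutions of the groups $G_1$ and $G_2$

We prove Theorem 2 by induction on $n$. The case $n=6$ is checked in Section 4.

Let $n\ge7$, $L=L_a$ and $N=N_a$, and let $x$ be the linear form with kernel $N$. Then $(L,x)$ is a pair. Let $J\subset G_a$ be the subgroup generated by all involutions. We claim that the ends $v,v'$ of any edge of $Y(L,x)$ lie in one $J$-orbit.

For the additional edges this is clear, since $s_r\in G_a$. Also $s_v\in G_a$ sends $v$ to $-v$. If $v\perp v'$, they are exchanged by the reflection in $v-v'\in N$, which belongs to $G_a$. So let $v'=v+c$, where $c\in N$ is isotropic and orthogonal to $v$. If $c\in2L$, the reflection in the unit vector $v+c/2$ has level $2$ and sends $v$ to $-v'$.

It remains to consider an odd multiple $c$ of a primitive vector $c_0$. The form $w$ is not in the span of $\hat v,\hat c,x$. Otherwise, evaluating at $v$, we would find that $w$ is one of $\hat v$, $\hat v+x$, $\hat v'$, $\hat v'+x$, contrary to (2). So there is an odd vector of $N$ having even products with $v$ and $c_0$. The map $L\to\mathbb Z^2$ given by these two products is surjective. Changing the vector modulo $2L$, we get an odd $o\in N$ orthogonal to $v$ and $c$.

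The vector $\kappa=-v-o\in N$ is even and orthogonal to $c$. Consider the Eichler transvection
$$T(y)=y+(y,c)\kappa-(y,\kappa)c-\tfrac12\kappa^2(y,c)c .$$
We have $T(y)-y\in N$ for all $y\in L$, so $T\in G_a$. Moreover $T(v)=v'$.

Choose $z\in L$ with $(z,c_0)=1$, and write $L=\langle z,c_0\rangle\oplus K$. Let $\sigma$ act as $1$ on the first summand and as $-1$ on $K$. This involution has level $2$ and fixes $c$, so $\sigma\in G_a$. Since $\sigma(\kappa)\equiv-\kappa\pmod{\mathbb Zc_0}$, we have $\sigma T\sigma=T^{-1}$. Hence $T=\sigma\cdot(\sigma T)$ is a product of two involutions of $G_a$. This proves the claim.

By Theorem 3, $J$ is transitive on the vertices of $Y(N)$. Take as a vertex a unit vector $v$ from a diagonal basis of $I$. Then $G_a=J\cdot\operatorname{Stab}(v)$. This stabilizer is the group $G_a$ in dimension $n-1$, so it is generated by involutions. Hence $G_a=J$. $\square$

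## 4. Calculations in dimension 6

Here we prove Theorems 2 and 3 for $n=6$. By (B), an odd admissible lattice $L$ has an orthogonal basis $e_0,\dots,e_6$ with $e_0^2=-a$ and $e_1^2=\dots=e_6^2=1$, where $a=|\det L|$. Put $\varepsilon=e_1+\dots+e_6$.

By Vinberg's calculation [V1], $O^+(L)$ is generated by the reflections in the following vectors, where $1\le i\le5$:
$$
\begin{array}{llll}
a=1:& e_{i+1}-e_i,\quad e_0+e_1+e_2+e_3; & -e_6.&\\[2pt]
a=2:& e_{i+1}-e_i,\quad e_0+e_1+e_2+e_3+e_4;\quad & -e_6,& r=e_0+2e_1.
\end{array}
$$
The reflections in the vectors before the semicolon generate a finite Weyl group $F$, of type $E_6$ for $a=1$ and $D_6$ for $a=2$. Put $\Delta=F(-e_6)$. Below, $i,j,k$ denote different indices from $1$ to $6$.

For $a=1$, the set $\Delta$ consists of the $27$ vectors
$$-e_i,\qquad e_0+e_i+e_j,\qquad 2e_0+\varepsilon-e_i .$$
They correspond to the lines on a cubic surface. They are pairwise incongruent modulo $2L$, and the product of two different ones is $0$ or $-1$.

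For $a=2$, the set $\Delta$ consists of the $32$ vectors
$$-e_i,\qquad e_0+e_i+e_j+e_k,\qquad 2e_0+\varepsilon+e_i .$$
The product of two different ones is $0$ or $-1$, except that $u$ and $2e_0+\varepsilon-u$ have product $-2$. The orbit $Fr$ consists of the $12$ vectors
$$e_0+2e_i,\qquad 3e_0+2\varepsilon-2e_i,$$
which lie in the radical class.

Let $W$ be generated by the reflections in $\Delta$ and, for $a=2$, in $Fr$. All elements of $W$ have level $2$. The group $F$ normalizes $W$, so $O^+(L)=WF$.

There is no even admissible lattice of signature $(5,1)$. By (B), all unit vectors of $L$ therefore have isomorphic complements, and they form one orbit. This orbit is $W\Delta$.

### 4.1. Theorem 3 for $n=6$

Let $(L,x)$ be a pair. Every unit vector is congruent modulo $2L$ to a vector of $\Delta$. By Lemma 3(a), $\Delta$ contains at least six vertices of $Y(N)$. By the products listed above, all vertices of $Y(N)$ in $\Delta$ lie in one component $\Sigma$ of $Y(L,x)$. Every vertex of $Y(N)$ is $W$-equivalent to one of them. So it suffices to show that each generator of $W$ preserves $\Sigma$.

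For $u\in\Delta$ there is $g\in\Delta\cap\Sigma$ with $|(g,u)|\le1$. Then $(g,s_ug)=1-2(g,u)^2=\pm1$, so $s_u\Sigma=\Sigma$.

Let $a=2$ and $r'\in Fr$. If $x(r')=1$, then $s_{r'}\Sigma=\Sigma$ because of the additional edges.

Let $x(r')=0$. We have $L=\mathbb Zr'\oplus M$ with $M\cong I_{5,1}$, and $x\ne w$ on $M$. By Lemma 3(a) there is a vertex $g\in Y(M\cap N)$. The space $M/2M$ has exactly $16$ classes of square $1$ modulo $4$. They are all represented in $\Delta\cap M$. By the action of $F$, it suffices to check this for $r'=r$, where we have the $5+10+1$ pairwise incongruent vectors
$$-e_i,\qquad e_0+e_1+e_i+e_j,\qquad 2e_0+\varepsilon+e_1\qquad(i,j\ne1).$$
The vector of $\Delta\cap M$ congruent to $g$ lies in $\Sigma$ and is fixed by $s_{r'}$. Hence $s_{r'}\Sigma=\Sigma$. $\square$

### 4.2. Theorem 2 for $n=6$

Identify $L_a$ with $L$ so that $r_1=-e_6$ and $r_2=r$. Then $G_a$ is the stabilizer of the linear form $y\mapsto (y,r_a)/a \bmod 2$. It contains $W$, so $G_a=W\cdot(F\cap G_a)$.

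Different vectors of $Fr_a$ define different linear forms. For $a=1$ this holds because the vectors of $\Delta$ are incongruent modulo $2L$. For $a=2$ one evaluates the twelve forms on $e_1,\dots,e_6$. Thus $F\cap G_a$ is the stabilizer of the vector $r_a$ in the finite reflection group $F$, and such a stabilizer is generated by reflections. Hence $G_a$ is generated by reflections. $\square$

This completes the proofs of Theorems 1, 2 and 3.
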